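# Gradient descent is optimal in dimension seven: the randomized complexity of stationary points in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the randomized query complexity of finding an $\epsilon$-stationary point of a smooth nonconvex function in every fixed dimension $d\ge7$. On $\mathbb R^d$ it is $\Theta(\epsilon^{-2})$, so gradient descent is already optimal in dimension seven. On the cube $[0,1]^d$, the setting introduced by Vavasis in 1993, it is $\Theta(\epsilon^{-2d/(d+4)})$; here both bounds are new. We prove the corresponding tight results for functions with Lipschitz $p$th derivative whenever $d>3+3/p$. In particular, cubic-regularized Newton is optimal in dimension five.

## 1. Introduction

Lower bounds in smooth optimization usually spend a new dimension on each query. For example, Zhang, Chen, Liu and Zhang [15] prove their convex lazy-Hessian lower bound for $T$ queries in dimension at least $3T$, and ask for a nonconvex counterpart. For convex functions a growing dimension is unavoidable, because cutting-plane methods need only $O(d\log(1/\epsilon))$ queries.

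Does nonconvex optimization also become easier when the dimension is fixed? The question goes back to Vavasis [12] and was taken up by Bubeck and Mikulincer [5]. Hollender and Zampetakis [9] list the complexity in fixed dimension $d\ge3$, and its higher-order version, as open problems. We solve these problems for randomized algorithms in all but a few small dimensions.

### The problem

Fix an integer $p\ge1$. Let $\mathcal X$ be $\mathbb R^d$ or $[0,1]^d$, and let $f:\mathcal X\to\mathbb R$ have a $1$-Lipschitz $p$th derivative. On $\mathbb R^d$ we also assume $f(0)-\inf f\le1$.

A point $x$ is *$\epsilon$-stationary* if $-\nabla f(x)$ is within distance $\epsilon$ of the normal cone of $\mathcal X$ at $x$. In the interior this means $\|\nabla f(x)\|\le\epsilon$. A query at $x$ returns $f(x),\nabla f(x),\dots,\nabla^pf(x)$.

Let $\mathsf Q_{\mathbb R}(\epsilon)$ and $\mathsf Q_\square(\epsilon)$ be the least numbers of queries with which a randomized algorithm outputs an $\epsilon$-stationary point with probability at least $2/3$ for every such $f$, on $\mathbb R^d$ and on the cube respectively.

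### Previous results

**On $\mathbb R^d$.** Gradient descent, cubic regularization [11] and $p$th-order regularization [4] give $O(\epsilon^{-(p+1)/p})$. Carmon, Duchi, Hinder and Sidford [6] proved a matching lower bound in dimension polynomial in $1/\epsilon$. For $p=2$, Wu et al. [13] recently reduced the dimension to $O(\log(1/\epsilon))$ and matched the gradient–Hessian tradeoff of [2, 7] there. They leave fixed dimension open.

In fixed dimension, the best lower bound I know is the planar bound $\Omega(1/\epsilon)$ [9, 10]. Trapping algorithms give $O(\epsilon^{-(d-1)})$ for $d\ge2$ [9, 16]. Dimension one is treated in [8].

**On the cube.** For $p=1$, Vavasis [12] obtained $O(\epsilon^{-2d/(d+2)})$, and Bubeck and Mikulincer [5] improved this to $\tilde O(\epsilon^{-2(d-1)/(d+1)})$. For $d=2$ the complexity is $\tilde\Theta(\epsilon^{-1/2})$ [12, 5, 9]. I know of no better lower bound for fully adaptive algorithms in any fixed dimension. The bound $\Omega(\epsilon^{-3/5})$ is conjectured for $d=3$ in [5]. For general $p$, Zhou, Sugiyama and Suzuki [16] obtained $\tilde O(\epsilon^{-(d-1)/(p+1)})$.

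### New results

All asymptotics are for $\epsilon\to0$ with $d$ and $p$ fixed.

**Theorem 1.** If $d>3+3/p$, then
$$\mathsf Q_{\mathbb R}(\epsilon)=\Theta\big(\epsilon^{-(p+1)/p}\big).$$

**Theorem 2.** If $d>3+3/p$, then
$$\mathsf Q_\square(\epsilon)=\Theta\Big(\epsilon^{-\frac{p+1}{p}\cdot\frac{d}{d+2p+2}}\Big).$$
The upper bound holds for every $d$.

The condition reads $d\ge7$ for $p=1$, $d\ge5$ for $p=2,3$, and $d\ge4$ for $p\ge4$.

**Theorem 3.** If $4\le d\le3+3/p$, then
$$\mathsf Q_{\mathbb R}(\epsilon)\ge\epsilon^{-d/3+o(1)},\qquad \mathsf Q_\square(\epsilon)\ge\epsilon^{-d/(2p+3)+o(1)}.$$
If $d=3$, then $\mathsf Q_\square(\epsilon)=\Omega(\epsilon^{-3/(2p+3)})$.

At $d=3+3/p$ these exponents match the upper bounds. The case $d=3$, $p=1$ proves the conjecture of [5]. All our hard functions are $C^\infty$, and the lower bounds hold even if a query returns derivatives of every order.

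For $p=1$ on the cube, the exponents of $1/\epsilon$ are as follows.

| $d$ | 3 | 4 | 5 | 6 | $\ge7$ |
|---|---|---|---|---|---|
| previous lower bound | 1/2 | 1/2 | 1/2 | 1/2 | 1/2 |
| **new lower bound** | 3/5 | 4/5 | 1 | 6/5 | $2d/(d+4)$ |
| **new upper bound** | 6/7 | 1 | 10/9 | 6/5 | $2d/(d+4)$ |
| previous upper bound | 1 | 6/5 | 4/3 | 10/7 | $2(d-1)/(d+1)$ |

Theorem 1 also applies to the cost model of [15], in which a Hessian costs $m\ge1$ gradients. For $p=2$, it is known that $O(d+d^{1/3}\epsilon^{-3/2})$ gradient queries suffice [7, 13]. So in each fixed dimension $d\ge5$ the optimal nonconvex cost is $\Theta(\epsilon^{-3/2})$, whatever $m$ is.

### Idea of the lower bound

Treat the last coordinate as time. The function rises with slope one, except in a thin valley that descends and turns at random. Hidden paths of this kind come from local search [3, 1, 14] and were used for smooth functions in [12, 5].

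The obstacle is that a valley of depth $D$ must have width about $D^{1/(p+1)}$, and a wide valley can be followed with long steps. We keep the valley shallow by placing it on the floor of a wide room, which holds nearly all the depth. The room has a hidden door, and the only efficient way to find it is to follow the valley.

A chain of rooms is again a valley, so we place it in a larger room, and repeat. The construction in [13] is also hierarchical, but it uses new coordinates at each level. Ours uses the same coordinates throughout, and the losses at the different levels are summable.

## 2. The upper bounds

Put $\lambda=(\epsilon/2)^{1/p}$, and let $P_x$ be the degree-$p$ Taylor polynomial of $f$ at $x$. A *descent step* from $x$ moves to a minimizer $x^+$ of
$$P_x(x')+\tfrac\epsilon2\|x'-x\|\qquad\text{over }x'\in\mathcal X,\ \|x'-x\|\le\lambda .$$

**Lemma 4.** If $\|x^+-x\|<\lambda$, then $x^+$ is $\epsilon$-stationary. Otherwise $f(x^+)\le f(x)-\epsilon\lambda/4$.

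*Proof.* In the first case, optimality puts $-\nabla P_x(x^+)$ within $\epsilon/2$ of the normal cone. Also $\|\nabla f(x^+)-\nabla P_x(x^+)\|\le\lambda^p=\epsilon/2$. In the second case, $f(x^+)\le f(x)-\epsilon\lambda/2+\lambda^{p+1}/2$. ∎

This gives the known upper bound in Theorem 1.

For the cube we combine the random warm start of Aldous [3] with a search of the remaining sublevel set. Divide the cube into $k^d$ closed cells of side $1/k>\lambda$. One query at the center of a cell $E$ gives the minimum $\mu(E)$ of the Taylor polynomial over $E$, and a minimizer $x_E$. With $e=(\sqrt d/k)^{p+1}$,
$$\big|\mu(E)-\min_Ef\big|\le e,\qquad f(x_E)\le\mu(E)+e .$$
The following algorithm stops as soon as a descent step finds a stationary point.

1. Sample $T=\lceil k^{d/2}\rceil$ cells independently and uniformly. Let $E_0$ be one with the smallest $\mu$. Call a cell $E$ *low* if $\mu(E)<\mu(E_0)$.
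2. Descend from $x_{E_0}$ to a point $x_1$ with $f(x_1)<\mu(E_0)-e$. Every cell containing a point of value at most $f(x_1)$ is then low.
3. Call two cells adjacent if they intersect. By breadth-first search, find the connected component $\mathcal C$ of low cells that contains $x_1$. Let $E_1$ minimize $\mu$ over $\mathcal C$.
4. Descend from the better of $x_1$ and $x_{E_1}$.

By symmetry, a fresh random cell is low with probability at most $1/(T+1)$. So step 3 uses $O(k^d/T)$ queries in expectation. Step 2 takes at most $8e/(\epsilon\lambda)+1$ descent steps.

In step 4, consecutive iterates lie in adjacent low cells, so they stay in $\bigcup\mathcal C$. There $f\ge\mu(E_1)-e$, while the starting value is at most $\mu(E_1)+e$. Hence step 4 finds a stationary point within $8e/(\epsilon\lambda)+1$ steps.

The expected number of queries is therefore
$$O\big(k^{d/2}+k^{-(p+1)}\epsilon^{-(p+1)/p}\big).$$
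Take $k=\lceil\epsilon^{-2(p+1)/(p(d+2p+2))}\rceil$, which satisfies $1/k>\lambda$ for small $\epsilon$. Markov's inequality gives the upper bound in Theorem 2.

## 3. Channels

From now on $d=n+1\ge3$, and points are written $(y,s)\in\mathbb R^n\times\mathbb R$. We write $|\cdot|$ for the sup norm and $\|\cdot\|$ for Euclidean and operator norms.

Fix a real number $q\ge p+1$. Theorems 1 and 2 use $q=p+1$. Constants $c,C>0$ depend only on $d,p,q$. The derivative order $j$ always ranges over $1,\dots,p+1$.

### Bumps and tubes

Fix a smooth function $\theta$ with $\theta=0$ on $(-\infty,1/3]$, $\theta'>0$ on $(1/3,2/3)$, and $\theta(t)+\theta(1-t)=1$. Let $\psi(t)=\int_0^t\theta$. Then $\psi$ is convex, vanishes for $t\le1/3$, and equals $t-1/2$ for $t\ge2/3$.

For $r\in(0,\infty)^n$ put
$$b_r(y)=\prod_{i=1}^n\big(1-\theta(|y_i|/r_i)\big).$$
A scalar $r$ stands for $(r,\dots,r)$. The bump $b_r$ equals $1$ where all $|y_i|\le r_i/3$, and it is supported where all $|y_i|\le2r_i/3$. We use two facts.

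**(B1)** Suppose $r_i(s)\ge\lambda\ge1$ and $|r^{(j)}(s)|+|\omega^{(j)}(s)|\le C\lambda^{1-j}$. Then $B=b_{r(s)}(y-\omega(s))$ satisfies
$$\|\nabla^jB\|\le C'\lambda^{-j},\qquad|\partial_sB|\le C'\|\nabla_yB\|.$$
The first bound is the chain rule. The second follows from $\partial_sB=-\sum_i\big(\omega_i'+(y_i-\omega_i)r_i'/r_i\big)\partial_iB$.

**(B2)** For scalar $r$, we have $\|\nabla b_r\|\ge c/r$ wherever $b_r\in[1/4,3/4]$. This follows from compactness and scaling.

**Lemma 5.** Let $u=E\,b_{r_1(s)}(y-\omega(s))+a(s)\,b_{r_2(s)}(y-\omega(s))$ with scalar radii. Suppose $E\ge0$ is constant, $a'=2$, $a\ge r_2$, and $|\omega'|,|r_1'|,|r_2'|\le C$. Then $\|\nabla(s-u)\|\ge c$.

*Proof.* Let $B$ be the second bump. For each $i$, the $y_i$-derivatives of the two terms have the same sign. So the identity in (B1) gives $|\partial_su-2B|\le C\|\nabla_yu\|$.

If $B\notin[1/4,3/4]$, it follows that $|1-\partial_su|+C\|\nabla_yu\|\ge1/2$. Otherwise (B2) gives $\|\nabla_yu\|\ge ca/r_2\ge c$. ∎

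**Definition.** A *channel* with *port* $\delta\ge2$, *length* $S\le\delta^q/4$ and *exit* $z\in\mathbb R^n$ is a family of smooth functions $u_D$ on $\mathbb R^n\times[0,S]$. It is indexed by the initial depth $D\in[\delta,\delta^q-2S]$ and satisfies:

- **(C1)** $u_D=(D+2s)b_\delta(y)$ near $s=0$, and $u_D=(D+2s)b_\delta(y-z)$ near $s=S$.
- **(C2)** $0\le u_D\le D+2s$.
- **(C3)** $\|\nabla^ju_D\|\le C_0\,\delta^{q-j}$.
- **(C4)** $\|\nabla(s-u_D)\|\ge c_0$.

Its *support* is the closure of the union of the supports of the $u_D$. It has *width at most* $W$ if $W\ge\delta$ and its support lies in $\{|y|\le W\}$; this implies $|z|\le W$. It has *section at most* $A$ if every slice $\{s=\text{const}\}$ of the support has volume at most $A$; this implies $A\ge\delta^n$.

We build channels from finitely many types of explicit pieces and from copies of earlier channels. The explicit pieces satisfy (C3) and (C4) with constants depending only on $d,p,q$. We take $C_0$ and $c_0$ to be the worst of those constants. Copies will always inherit (C3) and (C4) with no loss.

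A *phase* is a time interval $[s_0,s_0+\ell]$, on which we write $\vartheta=\theta((s-s_0)/\ell)$. A quantity *goes from $x$ to $x'$* during the phase if it equals $(1-\vartheta)x+\vartheta x'$. It is then constant near both ends, so phases join smoothly.

A *move* is the piece $(D+2s)b_\delta(y-\omega(s))$, where $\omega$ goes from $z$ to $z'$ and $\ell\ge\max(\delta,|z-z'|)$. By (B1) and Lemma 5, it satisfies (C2)–(C4). So does the *straight channel* $u_D=(D+2s)b_\delta(y)$, of any admissible length.

### The game

Our random channels have deterministic port and length, and depend on finitely many uniform random variables. Bounds on width and section hold for every outcome.

A randomized *player* knows the distribution. In each round it takes one of two actions.

- It *queries* a point and receives all derivatives, of all orders including zero, of all the $u_D$ there.
- It *guesses* a point $y\in\mathbb R^n$ and receives nothing. The guess is correct if $|y-z|\le2\delta$.

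Let $\tau\in\{1,2,\dots,\infty\}$ be the round of the first correct guess. The channel is *$(M,\eta)$-hard* if every player has
$$\mathbb E\min(\tau,M)\ge(1-\eta)M .$$
Since $\tau\ge1$, every channel is $(M,0)$-hard for $M\le1$.

The next lemma is our tool for transferring hardness. Its setting is as follows.

- $v$ is an $(M,\eta)$-hard channel with port $\delta$ and exit $z$.
- $\Xi$ is independent of $v$, and $u$ is a channel determined by $(v,\Xi)$.
- During one fixed phase of $u$, the point $\omega$ goes from $z$ to a point $\zeta=\zeta(\Xi)$. Let $X$ be the set of $(y,s)$ in this phase with $\vartheta\le1/2$ and $|y-\omega(s)|\le\delta$.
- A *blind oracle* answers queries to $u$, possibly incorrectly, without knowing $\Xi$. It makes at most one query to $v$ per answer, and none for points in the fixed phase.

Call an action *lucky* if it is a correct guess for $u$, or a query outside $X$ whose blind answer is wrong.

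**Lemma 6.** Suppose that, given $v$, each fixed action is lucky with probability at most $\pi$. Run a player against the true and the blind oracle with the same coins. Let $\tau_1$ be the first round in which the blind run queries $X$. Then:

(a) $\mathbb E\min(\tau_1,M)\ge(1-\eta)M$.

(b) For any $T$, with probability at least $1-\pi T$, the two runs agree up to and including the action of round $\min(\tau_1,\lfloor T\rfloor)$, and make no correct guess in these rounds.

In particular, $u$ is $(M,\eta+\pi M)$-hard.

*Proof.* (a) A player for $v$ can sample $\Xi$ and simulate the blind run round by round. Whenever a query $(y,s)$ lies in the fixed phase with $\vartheta\le1/2$, it guesses $(y-\vartheta\zeta)/(1-\vartheta)$. This guess is correct if the query lies in $X$.

(b) Given $v$ and the coins, the actions of the blind run are fixed and independent of $\Xi$. By a union bound, with probability at least $1-\pi T$ none of the first $\lfloor T\rfloor$ is lucky. On this event the runs agree as stated, by induction on the round.

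For the last claim take $T=M$. On the event in (b), $\min(\tau,M)\ge\min(\tau_1,M)$. ∎

## 4. Two operations on channels

The first operation multiplies the hardness and keeps the port.

**Lemma 7 (chaining).** Let $v$ be $(M,\eta)$-hard, with port $\delta$, length $S$, width at most $w$ and section at most $A$. Let $K$ be a power of two with $K(S+Cw)\le\delta^q/4$. Then there is a channel with port $\delta$, length at most $K(S+Cw)$ and width at most $CK^{1/n}w$ that is
$$\big(KM,\ \eta+CMA/w^n\big)\text{-hard}.$$

*Proof.* We first join two independent copies $v,v'$ of an $(M,\eta)$-hard channel of width at most $W$ and section at most $A$.

Let $r\ge\delta$, and let $\xi$ be uniform in $[-r,r]^n$. Run $v_D$, then make a move of duration $\ell=W+r$ from its exit to $\xi$, then run $v'_{D+2(S+\ell)}$ translated by $\xi$. The result has length $2S+W+r$, width at most $W+r$ and section at most $A$.

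Apply Lemma 6 with $\Xi=(\xi,v')$, taking the move as the fixed phase. The blind oracle is truthful on the first copy and answers as for the zero function afterwards. A lucky action is one of the following:

- a query within $\delta$ of $\omega(s)$, with $\vartheta>1/2$;
- a query in the support of the translated $v'$;
- a correct guess.

Given $v$ and $v'$, each confines $\xi$ to a set of volume at most $4^nA$. So we may take $\pi=2^nA/r^n$.

Fix a player for the joined channel, and define a player for $v'$ as follows. It samples $v$ and $\xi$, and privately simulates the blind run until round $\tau_1$. If $\tau_1>2M$, it never guesses. Otherwise it answers round $\tau_1$ truthfully, which needs no access to $v'$. It then continues truthfully, using one action against $v'$ per round and translating queries and guesses by $-\xi$. Let $\tau_2$ be the round of its first correct guess. Then $\mathbb E\min(\tau_2,M)\ge(1-\eta)M$.

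On the event of Lemma 6(b) with $T=2M$, either $\tau>2M$ or $\tau=\tau_1+\tau_2$. In both cases
$$\min(\tau,2M)\ge\min(\tau_1,M)+\min(\tau_2,M).$$
So the joined channel is $(2M,\eta+2\pi M)$-hard.

Now let $K=2^m$, and join $m$ times. At step $i$ use
$$r_i=w\,(2^i\nu_i^2)^{1/n},\qquad\nu_i=\min(i,\,m+1-i).$$
Step $i$ increases $\eta$ by at most $CMA/(w^n\nu_i^2)$, and $\sum_i\nu_i^{-2}\le4$.

The width bounds $W_i=w+r_1+\dots+r_i$ satisfy $W_i\le Cw(2^ii^2)^{1/n}$ and $W_m\le Cw2^{m/n}$. The lengths satisfy $S_i=2S_{i-1}+W_i$. Since $n\ge2$,
$$S_m/2^m=S+\sum_i2^{-i}W_i\le S+Cw .\qquad∎$$

Chaining must stop when the length approaches $\delta^q$. The second operation enlarges the port while keeping almost all of the hardness.

**Lemma 8 (enclosing).** Let $v$ be $(M,\eta)$-hard, with port $\delta$, length $S$ and width at most $W$. Let $3\delta\le\hat\delta\le W$, and put $\rho=(W^n/\hat\delta)^{1/(n-1)}\ge W$. Suppose
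$$\ell\ge20\rho\log\rho,\qquad S+8\ell\le\delta^q/4 .$$
Then there is a channel with port $\hat\delta$, length $S+7\ell$, width at most $3\ell$ and section at most $(14W)^n$ that is $(M,\eta+\pi M)$-hard, where
$$\pi=\Big(\frac{2\delta}{W}\Big)^n+\frac{(2\hat\delta)^d}{\ell\,W^n}.$$

*Proof.* **Construction.** We place $v$ in a room and then flatten the room into a thin slab of the same volume. The valley leaves through the side of the slab, at a random place and time.

Let $\xi$ be uniform in $[-1,1]^n$ and $\xi_0$ uniform in $[0,1]$, independent of each other and of $v$. Put $a=\hat\delta+2s$ and
$$u_D=(D-\hat\delta)\,h+I .$$
The functions $h$ and $I$ do not depend on $D$. They are defined on eight consecutive phases. Phase 3 has duration $S$, and the others have duration $\ell$. In the table, $z$ is the exit of $v$, and
$$H=b_{9(\hat\delta,\rho,\dots,\rho)}(y),\qquad B=b_{\hat\delta}(y-\omega(s)).$$

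| Phase | $h$ | $I$ | Parameters |
|---|---|---|---|
| 1 | $b_{\hat\delta}(y)$ | $a\,b_r(y)$ | $r$ goes from $\hat\delta$ to $\delta$ |
| 2 | $b_r(y)$ | $a\,b_\delta(y)$ | $r$ goes from $\hat\delta$ to $9W$ |
| 3 | $b_{9W}(y)$ | $v_{\hat\delta+4\ell}(y,s-2\ell)$ | |
| 4 | $b_{9W}(y)$ | $a\,b_\delta(y-\omega)$ | $\omega$ goes from $z$ to $W\xi$ |
| 5 | $b_{9w(s)}(y)$ | $a\,b_\delta(y-\omega)$ | $\omega_i=w_i(s)\xi_i$ |
| 6 | $1-(1-H)(1-B)$ | $a\,b_\delta(y-\omega)$ | $\omega$ as in (1) |
| 7 | $B+(1-\vartheta)H$ | $a\,b_\delta(y-\omega)$ | $\omega=\hat z$ |
| 8 | $B$ | $a\,b_r(y-\omega)$ | $\omega=\hat z$; $r$ goes from $\delta$ to $\hat\delta$ |

In phase 5, $w_1=W^{1-\vartheta}\hat\delta^{\vartheta}$ and $w_i=W^{1-\vartheta}\rho^{\vartheta}$ for $i\ge2$. Thus $\prod_iw_i=W^n$ throughout. In phase 6,
$$\omega_1=\hat\delta\xi_1+\hat\delta\,\psi\big(\ell(2\vartheta-\xi_0)/\hat\delta\big),\qquad\omega_i=\rho\xi_i\quad(i\ge2).\tag{1}$$
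The new exit $\hat z$ is the final value of $\omega$ in phase 6.

On the support of $B$ we have $y_1>-2\hat\delta$ and $|y_i|<2\rho$ for $i\ge2$. Hence
$$H=1\text{ near every point of }\operatorname{supp}B\text{ with }y_1<3\hat\delta.\tag{2}$$
In particular $h=H$ at the start of phase 6. At its end $\omega_1\ge\ell-2\hat\delta\ge18\hat\delta$, so $B$ and $H$ have disjoint supports and $h=B+H$. The pieces therefore join smoothly.

We have $a\le2(S+8\ell)\le\delta^q/2$ throughout, so the depth used in phase 3 is admissible. Conditions (C1) and (C2), and the bounds on width and section, can be read from the table.

We will also use the following property, again read from the table:
$$\text{in phases 2–7, }h=1\text{ on a neighborhood of }\operatorname{supp}I.\tag{3}$$

**Condition (C3).** The $j$th derivatives of all the radii and centers are at most $C\hat\delta^{1-j}$. In phase 5 this holds because $|w_i^{(j)}|\le C\rho\,((\log\rho)/\ell)^j\le C\rho^{1-j}$. The other phases are immediate.

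By (B1), $\|\nabla^jh\|\le C\hat\delta^{-j}$. Outside phase 3, also $\|\nabla^jI\|\le C\delta^{q-j}$. Since $D\le\hat\delta^q$ and $\delta^{q-j}\le\hat\delta^{q-j}$, this gives (C3) outside phase 3.

In phase 3, by (3), $u_D$ is locally either $(D-\hat\delta)h$ or a constant plus $I$. So (C3) holds there with the same $C_0$.

**Condition (C4).** Lemma 5 covers phases 1 and 8. In phases 2–7, on $\operatorname{supp}I$, property (3) reduces the claim to Lemma 5 or to (C4) for $v$.

Off $\operatorname{supp}I$ it suffices to prove
$$\partial_sh\le C\|\nabla_yh\|,$$
because then $\partial_s(s-u_D)+C\|\nabla_yu_D\|\ge1$. In phases 2–5 this is (B1). In phase 7, $\partial_sh\le0$.

In phase 6, $\partial_sh=-\omega_1'(1-H)\partial_1B$ with $0\le\omega_1'\le C$. Suppose this is positive. Then $\partial_1B<0$. By (2), $y_1\ge3\hat\delta$, so $\partial_1H\le0$. Therefore
$$|\partial_1h|=(1-B)|\partial_1H|+(1-H)|\partial_1B|\ge\partial_sh/C .$$

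**Hardness.** Apply Lemma 6 with $\Xi=(\xi,\xi_0)$, taking phase 4 as the fixed phase. The blind oracle is truthful in phases 1–3, and replaces $I$ and $B$ by zero in phases 4–8. A lucky action is of one of two kinds.

The first kind is a query outside $X$, in phases 4–7, with $|y-\omega(s)|\le\delta$. Given $v$ and $\xi_0$, the point $\omega(s)$ is then uniform in a box of volume at least $W^n$. So this has probability at most $(2\delta/W)^n$.

The second kind is a correct guess, or a query in phases 6–8 with $y_1\ge3\hat\delta$ and $|y-\omega(s)|\le\hat\delta$. By (2), these include all queries at which deleting $B$ matters. They also include the support of $I$ in phase 8.

For the second kind, writing $\omega=\hat z$ in the case of a guess, we have $|y-\omega|\le2\hat\delta$ and $\omega_1\ge2\hat\delta$. The latter puts $\psi$ in (1) in its affine range. Given $\xi_1$, the variable $\xi_0$ must therefore lie in an interval of length $4\hat\delta/\ell$. Each $\xi_i$ with $i\ge2$ must lie in an interval of length $4\hat\delta/\rho$. The probability is at most
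$$\frac{4\hat\delta}{\ell}\Big(\frac{2\hat\delta}{\rho}\Big)^{n-1}=\frac{(2\hat\delta)^d}{\ell\,W^n}.\qquad∎$$

## 5. The recursion

In this section $d\ge4$ and $q>d/(d-3)$, that is, $d/q<n-2$. Choose $\beta$ with
$$\frac{n-1}{n-2}<\beta<\frac{q(n-1)}d .$$
Then choose $\alpha>0$ so small that
$$\max\Big\{1+\frac nq,\ \ \frac{\beta d}q,\ \ 1+\frac{n-1}\beta\Big\}<n-1-(n+3)\alpha.\tag{4}$$

Let $c_*\in(0,1]$ be a constant to be chosen below. Write $\mathcal P(N,\eta,W)$ for the following statement:

> There is a $(c_*N,\eta)$-hard channel with port $N^{1/q}$, length at most $\eta N$ and width at most $W$.

Put $W(N,t)=(t^{n+1}N^{n-1})^{1/n}$.

**Lemma 9.** There are constants $C_1\ge8$ and $N_0$, independent of $c_*$, with the following property. Let $N\ge N_0$, and let $N'/N\ge3^q$ be a power of two. Suppose
$$N^{-\alpha}\le t\le1,\qquad\eta+C_1t\le\tfrac1{10},\qquad(N')^{d/q}\le t^{n+3}N^{n-1}.\tag{5}$$
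Then $\mathcal P(N,\eta,W(N,t))$ implies $\mathcal P\big(N',\ \eta+C_1t,\ C_1(N^{n-1}N')^{1/n}\big)$.

*Proof.* Apply Lemma 8 with $W=W(N,t)$, $\hat\delta=(N')^{1/q}$ and $\ell=tN$. Its hypotheses hold:

- $\hat\delta\ge3\delta$, because $N'\ge3^qN$.
- By (5), $\hat\delta^d\le t^2W^n$, so $\hat\delta\le W$.
- $\rho^{n-1}=W^n/\hat\delta\le\ell^{n-1}N^{-1/q}$ and $\ell\le N$, so $\ell\ge20\rho\log\rho$ for large $N$.
- $S+8\ell\le(\eta+8t)N\le N/4$.

By (4), $N^{1+n/q}\le t^{n+2}N^{n-1}=tW^n$. Since $M=c_*N\le N$, the increase in $\eta$ is at most
$$\pi N=\frac{2^nN^{1+n/q}}{W^n}+\frac{2^d\hat\delta^d}{t\,W^n}\le(2^n+2^d)\,t .$$

Now apply Lemma 7 with $w=3\ell$ and $K=N'/N$. The further increase in $\eta$ is at most $CNW^n/\ell^n=Ct$. The length is at most $(\eta+Ct)N'$, which is at most $N'/10$ when $C_1$ is large enough. The width is at most $CK^{1/n}N=C(N^{n-1}N')^{1/n}$. ∎

**Proposition 10.** There is $c_*>0$ such that $\mathcal P\big(N,\tfrac1{10},CN^{(1+d/q)/n}\big)$ holds for every sufficiently large power of two $N$.

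*Proof.* Put $\eta_N=\frac1{20}-N^{-\alpha/2}$. After enlarging $N_0$, we first prove by induction that
$$\mathcal P\big(N,\eta_N,W(N,N^{-\alpha})\big)\quad\text{for all powers of two }N\ge N_0.\tag{6}$$
Set $N_1=(2N_0)^\beta$ and $c_*=1/N_1$.

For $N_0\le N<N_1$, use the straight channel of length $1$. It is $(c_*N,0)$-hard because $c_*N\le1$. Its width $N^{1/q}$ is small enough by (4).

For a power of two $N'\ge N_1$, let $N$ be the largest power of two not exceeding $(N')^{1/\beta}$. Then $N\ge N_0$ and $N^\beta\le N'\le(2N)^\beta$. Take $t=N^{-\alpha}$. If $N_0$ is large, then $N'/N\ge3^q$ and $\eta_N+C_1t\le\eta_{N'}$. The second term in (4) gives the last condition in (5). The third term in (4) gives
$$C_1^nN^{n-1}N'\le C_1^n(N')^{1+(n-1)/\beta}\le W\big(N',(N')^{-\alpha}\big)^n .$$
So Lemma 9 proves (6) for $N'$.

We finish with one more step, now with the constant $t=1/(20C_1)$. Given a large power of two $N'$, let $N$ be the least power of two with $t^{n+3}N^{n-1}\ge(N')^{d/q}$. Then $N^{n-1}\le C(N')^{d/q}$. Since $d/q<n-1$, both $N$ and $N'/N$ tend to infinity with $N'$.

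For large $N'$ we have $t\ge N^{-\alpha}$, so (6) implies $\mathcal P(N,\frac1{20},W(N,t))$. Lemma 9 gives $\mathcal P(N',\frac1{10},W')$ with $(W')^n\le C(N')^{1+d/q}$. ∎

## 6. From channels to objective functions

**Proposition 11.** Let $d\ge3$. Suppose there is an $(M,\frac1{10})$-hard channel with port $\delta=N^{1/q}$, length $S\le N/10$ and width at most $W\le c_1N$, where $c_1$ is a sufficiently small constant. Put $R=(W^nN)^{1/d}$. Then:

(a) $\mathsf Q_{\mathbb R}(\epsilon)\ge M/2-1$ for $\epsilon\le c\,\delta^{1-q}$.

(b) $\mathsf Q_\square(\epsilon)\ge M/2-1$ for $\epsilon\le c\,R^{-p}\delta^{p+1-q}$.

*Proof.* Put $k=\lceil(N/W)^{1/d}\rceil$, $P=10W$ and $L=\sqrt n\,kP$. Then $L=\Theta(R)$. For small $c_1$, the depth $D=9L$ is at most $N/2$, so it is admissible. Extend $u=u_D$ to $\mathbb R^d$ by
$$u=\begin{cases}(D+2s)\,b_\delta(y),&s\le0,\\[2pt]\big(1-\theta((s-S)/\delta)\big)(D+2s)\,b_\delta(y-z),&s\ge S.\end{cases}$$
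Let $Z=\{S\le s\le S+\delta,\ |y-z|\le\delta\}$. On $\{s\ge-4L\}$ we have $D+2s\ge\delta$. So on this region $0\le u\le N$ and $\|\nabla^ju\|\le C\delta^{q-j}$, and $\|\nabla(s-u)\|\ge c$ outside $Z$.

**Step 1: a function that is bounded below.** We take a smoothed maximum of $s-u$ and a cone. Define
$$g=\sqrt{\delta^2+\|y\|^2}-2s-11L,\qquad G=g-(s-u),\qquad F=s-u+L\,\psi(G/L).$$
There are two regions where $F$ is simple.

- If $\|y\|\le L$ and $s\ge-L/3$, then $u\le9L+2s$ gives $G\le-s\le L/3$. So $F=s-u$.
- If $s\le-4L$, then $u\ge\min(0,9L+2s)$ gives $G\ge L$. So $F=g-L/2$.

Near any other point, $u=(D+2s)b$ with $b=b_\delta(y)$; both sides vanish if $\|y\|>L$. At such points $\|\nabla^jG\|\le CL\delta^{-j}$. The chain rule now gives
$$\|\nabla^{p+1}F\|\le C\delta^{q-p-1}\quad\text{on }\mathbb R^d.\tag{7}$$
Since $F\ge\max(s-u,\ g-L/2)$ and $F(0)\le0$, we also have $F(0)-\inf F\le CN$.

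We claim that
$$\|\nabla F\|\ge c\quad\text{outside }Z.\tag{8}$$
This is clear in the two simple regions. Elsewhere put $\lambda=\theta(G/L)$. Then
$$\partial_sF=(1-\lambda)(1-2b)-2\lambda,\qquad\nabla_yF=-(1-\lambda)\nabla_yu+\lambda\nabla_yg .$$
If $b\ge3/4$, then $\partial_sF\le-1/2$. Otherwise $|y|\ge\delta/3$, so $\|\nabla_yg\|\ge1/4$. The $i$th coordinates of $-\nabla_yu$ and $\nabla_yg$ both have the sign of $y_i$, so
$$\|\nabla_yF\|\ge\max\{\lambda/4,\ (1-\lambda)\|\nabla_yu\|\}.$$
By (B2) this is at least $c$, unless $\lambda\le1/10$ and $b\le1/4$. In that case $\partial_sF\ge1/4$. This proves (8). The same formulas show that $y_i\,\partial_iF\ge0$ for $s\le0$.

**Step 2: proof of (a).** For a small constant $c$, the function $f(x)=cF(\delta x)/N$ belongs to our class, by (7). By (8), for $\epsilon\le c'\delta^{1-q}$, all of its $\epsilon$-stationary points satisfy $\delta x\in Z$.

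An algorithm making $T$ queries to $F$ yields a player for the channel.

- A query with $s<0$ is answered directly.
- A query with $0\le s<S$ is answered using one query to the channel.
- A query with $s\ge S$ becomes the guess $y$, and is answered as if $u=0$.
- The output becomes a final guess.

The simulation is exact until the first correct guess. So if the algorithm succeeds with probability at least $2/3$, then $\mathbb P(\tau\le T+1)\ge2/3$. If $T+1\le M/2$, this gives $\mathbb E\min(\tau,M)\le2M/3$, which contradicts hardness.

**Step 3: coiling the channel into a cube.** The channel lies in a cylinder of volume $O(R^d)$. We fold it into a box of side $\Theta(R)$ without creating stationary points. Write $x=(x',x_d)$.

Order the grid $\{0,P,\dots,(k-1)P\}^n\times\{P,\dots,kP\}$ as a nearest-neighbor path $\Gamma_0,\dots,\Gamma_{k^d-1}$. Start at $\Gamma_0=(0,P)$, and finish each horizontal layer before stepping up to the next.

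Let $\iota(x)$ be the index of the grid point nearest to $x$ if $x_d\ge P/2$, and let $\iota(x)=0$ otherwise. Apart from ties, which have measure zero, $\iota$ is nondecreasing in $x_d$. Take a fixed smooth probability density on $[-1,1]^d$, rescale it to a density $\varphi$ on $[-W,W]^d$, and put
$$\sigma(x)=x_d+W\,(\iota*\varphi)(x).$$
Then $\partial_d\sigma\ge1$, and $\sigma=x_d$ for $x_d\le4W$. Since $Wk^d\le2^dN$, we have $\|\nabla^j\sigma\|\le CNW^{-j}\le C\delta^{q-j}$.

Put $s_i=(\Gamma_i)_d+iW$. Consecutive values differ by $W$ or $11W$, and the last is at least $N\ge S+\delta$. Define a curve $(\chi(s),m(s))\in\mathbb R^n\times\mathbb R$ as follows.

- For $s\le s_0=P$ it is $(0,s)$.
- During the phase $[s_i,s_{i+1}]$ it traverses the edge from $\Gamma_i$ to $\Gamma_{i+1}$. The horizontal part $\chi$ is interpolated by $\vartheta$, and the height $m$ linearly.
- After the last vertex it is constant.

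Then $\chi$ is smooth and $|\chi^{(j)}|\le CW^{1-j}$. On the $i$th edge, $s-m(s)\in[iW,(i+1)W]$.

At sup-distance less than $5W$ from the $i$th edge, $\iota\in\{i,i+1\}$. At sup-distance less than $5W$ from the initial ray, $\iota=0$. Hence, if $s\le N$ and $x$ is within sup-distance $3W$ of $(\chi(s),m(s))$, then
$$\big|\sigma(x)-x_d-(s-m(s))\big|\le W,\qquad\|\nabla^j\sigma(x)\|\le CW^{1-j}.\tag{9}$$

Define the deterministic map
$$\Psi(x)=\big(x'-\chi(\sigma(x)),\ \sigma(x)\big).$$
Suppose $\Psi(x)=(y,s)\in\operatorname{supp}u$. Then $|x'-\chi(s)|\le W$, so (9) gives $|\sigma(x',m(s))-s|\le W$. Since $\sigma(x)=s$ and $\partial_d\sigma\ge1$, it follows that $|x_d-m(s)|\le W$.

Thus $x$ is within $W$ of the curve, and (9) gives $\|\nabla^j\Psi(x)\|\le CW^{1-j}$. Also $\det\nabla\Psi=\partial_d\sigma\ge1$, so $\|\nabla\Psi(x)^{-1}\|\le C$.

**Step 4: proof of (b).** On the box $\Lambda=[-kP,kP]^n\times[-4L,(k+1)P]$ define
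$$\tilde F=\begin{cases}F,&x_d\le0,\\ \sigma-u\circ\Psi,&x_d\ge0.\end{cases}$$
Near $x_d=0$ in $\Lambda$, the map $\Psi$ is the identity and $F=s-u$. So $\tilde F$ is smooth. By Step 3 and $W\ge\delta$, it satisfies the bound (7).

Moreover $\|\nabla\tilde F\|\ge c$ outside $\Psi^{-1}(Z)$. For $x_d\le0$ this is (8). For $x_d\ge0$ with $\Psi(x)\in\operatorname{supp}u$, it follows from $\tilde F=(s-u)\circ\Psi$ and the bound on $(\nabla\Psi)^{-1}$. At all other points $\partial_d\tilde F=\partial_d\sigma\ge1$.

The outward normal derivative of $\tilde F$ is nonnegative on every face of $\Lambda$:

- On the bottom face, $\partial_d\tilde F=-2$.
- On a side face with $x_d\le0$, we have $x_i\,\partial_iF\ge0$.
- The rest of the boundary is more than $W$ from the curve, so $\tilde F=\sigma$ near it. On the top face $\partial_d\sigma\ge1$. Near a face $x_i=\pm kP$, the function $\sigma$ does not depend on $x_i$.

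So the distance from $-\nabla\tilde F$ to the normal cone equals $\|\nabla\tilde F\|$ everywhere on $\Lambda$.

All sides of $\Lambda$ have length $\Theta(R)$. Let $\mathcal A$ be the coordinatewise increasing affine map from $[0,1]^d$ onto $\Lambda$; it preserves the sign conditions above. Then $f=cR^{-p-1}\delta^{p+1-q}\,\tilde F\circ\mathcal A$ belongs to our class. For $\epsilon\le c'R^{-p}\delta^{p+1-q}$, all of its $\epsilon$-stationary points satisfy $\Psi(\mathcal Ax)\in Z$. Since $\Psi$ is deterministic, the simulation of Step 2 applies. ∎

## 7. Proofs of the lower bounds

Let $d\ge4$, $q\ge p+1$ and $q>d/(d-3)$. Proposition 10 gives channels with $M=c_*N$ and $W^n=\Theta(N^{1+d/q})$. Here $W=o(N)$ and $R=\Theta(N^{2/d+1/q})$.

Proposition 11 shows that $\Omega(N)$ queries are needed on $\mathbb R^d$ when $\epsilon\le cN^{-(1-1/q)}$, and on the cube when $\epsilon\le cN^{-(1-1/q+2p/d)}$. Taking the largest admissible power of two $N$ gives
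$$\mathsf Q_{\mathbb R}(\epsilon)=\Omega\big(\epsilon^{-1/(1-1/q)}\big),\qquad\mathsf Q_\square(\epsilon)=\Omega\big(\epsilon^{-1/(1-1/q+2p/d)}\big).\tag{10}$$

If $d>3+3/p$, we may take $q=p+1$. Then (10) matches Section 2, which proves Theorems 1 and 2.

If $4\le d\le3+3/p$, let $q$ decrease to $d/(d-3)$. Then $1-1/q$ tends to $3/d$, and (10) gives Theorem 3 for these dimensions.

Finally let $d=3$ and $q=p+1$. The straight channel of length $1$ is $(1,0)$-hard and has section at most $(2\delta)^2$. Apply Lemma 7 to it with $w=C'\delta$, and with $K$ the largest power of two below $c'\delta^p$. Choose first $C'$ large and then $c'$ small.

For large $\delta$, the result is $(K,\frac1{10})$-hard, with length at most $\delta^q/10$ and width bound $W=\Theta(\delta^{1+p/2})=o(\delta^q)$. Thus $R^3=\Theta(\delta^{2p+3})$. Proposition 11(b) gives $\mathsf Q_\square(\epsilon)=\Omega(\epsilon^{-3/(2p+3)})$. ∎

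**What remains open.** The exponents are not determined for $3\le d<3+3/p$. This leaves $d=3,4,5$ for $p=1$, $d=3,4$ for $p=2$, and $d=3$ for $p\ge3$. Theorem 1 also gives the deterministic complexity on $\mathbb R^d$, because its upper bound is deterministic. The deterministic complexity on the cube remains open for $d\ge3$.
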